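\documentclass[11pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title[The boundary of the singular set in optimal transport]{The boundary of the singular set in optimal transport to polyhedral domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the asymptotic behavior of the optimal transport potential at a continuity point which is mapped to a reentrant corner or edge of the target. As a consequence, the set of discontinuities ends there along a $C^1$ submanifold of codimension two, and the jump of the map at distance $s$ from it is asymptotic to an explicit multiple of $s/|\ln s|$.
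\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the optimal transport map onto a non-convex polyhedral domain, near the points where its set of discontinuities ends.

Let $\Omega,\Omega^*\subset\R^n$, $n\ge2$, be bounded domains. Let $f\in C^\alpha(\overline\Omega)$ and $g\in C^\alpha(\overline{\Omega^*})$, $0<\alpha<1$, be positive densities of equal mass. By Brenier \cite{Br}, the optimal map from $f$ to $g$ for the quadratic cost is $T=Du$, where $u$ is a convex weak solution of
\begin{equation}\label{OT}
\det D^2u=\frac{f}{g(Du)}\quad\text{in }\Omega,\qquad Du(\Omega)=\Omega^*.
\end{equation}
Caffarelli \cite{C1} proved that $T$ is continuous if $\Omega^*$ is convex, and showed that otherwise the singular set
$$\Sigma=\{x\in\Omega\mid u\text{ is not differentiable at }x\}$$
can be nonempty. Figalli-Kim \cite{FK} proved regularity outside a closed null set. Recently Chen-Li-Li-Liu-Wu \cite{CLLLW} bounded the dimension of this closed set by $n-1$. In the plane, Yu \cite{Yu} and Figalli \cite{F1} showed that $\Sigma$ is a $C^1$ curve outside a countable set. For a target made of separated convex pieces, the regularity of $\Sigma$ was studied by Kitagawa-McCann \cite{KM} and Chen-Liu \cite{CL}. For polygons, Chen-Li-Liu obtained the following description.

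\begin{theoremA}[Theorem 1.1, \cite{CLL}]
Let $n=2$, $f=g=1$, and let $\Omega^*$ be a non-convex polygonal domain. Then $\Sigma$ is locally a smooth curve, except at finitely many of its points. Each of these is either isolated in $\Sigma$, or has a neighborhood in which $\Sigma$ is a finite union of Lipschitz curves.
\end{theoremA}

McCann-Rakshit \cite{McR} then bounded the total length of $\overline\Sigma\cap\Omega$. For the regularity of the inverse map, see \cite{AC,MR,HL}. The fine structure of the singular set is among the open questions in \cite[Section 5]{MR}.

However, $\Sigma$ is not closed in general, and Theorem A says nothing about the points of
$$\Gamma=(\overline\Sigma\setminus\Sigma)\cap\Omega .$$
At a point of $\Sigma$ the map sends the different sides to separated parts of the target, and one can work on each side in turn. At a point of $\Gamma$ the jump closes and there is no such separation. Rakshit-Sen \cite{RS} recently gave an explicit planar example in which the jump closes like a square root. To our knowledge, the behavior of $u$ and $\Sigma$ at $\Gamma$ has remained unknown for polygonal targets. This includes the existence of a tangent to $\Sigma$, and in higher dimensions the regularity of $\Gamma$ itself. We answer these questions at all reentrant corners in the plane and along all reentrant edges in $\R^n$.

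Let $W\subset\R^n$ be a closed convex cone with nonempty interior. Set
$$L=W\cap(-W),\qquad k=n-\dim L,$$
and suppose $k\ge2$. Assume that for some $r_0>0$,
\begin{equation}\label{setup}
x_0\in\Omega\setminus\Sigma,\qquad y_0=T(x_0),\qquad \Omega^*\cap B_{r_0}(y_0)=B_{r_0}(y_0)\setminus(y_0+W).
\end{equation}
When $k=2$, the point $y_0$ is a reentrant vertex if $n=2$, and lies on a reentrant edge $y_0+L$ of dimension $n-2$ in general. We assume neither convexity of $\Omega$ nor strict convexity of $u$.

Our first theorem gives the leading term of $u$ at $x_0$.

\begin{theorem}\label{thm-1}
Let $u$ solve \eqref{OT} and assume \eqref{setup}. Then there are linear coordinates $(\xi_1,\xi',\xi'')\in\R\times\R^{k-1}\times\R^{n-k}$ centered at $x_0$ such that, as $x\to x_0$,
\begin{equation}\label{expansion}
u(x)-u(x_0)-y_0\cdot(x-x_0)=\frac{1+o(1)}2\Big(t^{-\frac2k}\xi_1^2+t^{\frac{2}{k(k-1)}}|\xi'|^2+|\xi''|^2\Big),
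\end{equation}
where $t=-\ln|x-x_0|$.
\end{theorem}

By convexity, it follows that the oscillation of $T$ on $B_r(x_0)$ is comparable to $r|\ln r|^{2/(k(k-1))}$. In particular, $T$ is never Lipschitz at $x_0$.

\begin{theorem}\label{thm-2}
Let $u$ solve \eqref{OT} and assume \eqref{setup} with $k=2$. Then $x_0\in\Gamma$, and the following hold in a neighborhood of $x_0$.

$\mathrm{(i)}$ $\Gamma$ is a $C^1$ submanifold of dimension $n-2$, and $T|_\Gamma$ is a $C^1$ diffeomorphism onto an open subset of $y_0+L$.

$\mathrm{(ii)}$ $\Sigma\cup\Gamma$ is a $C^1$ hypersurface with boundary $\Gamma$.

$\mathrm{(iii)}$ For $x\in\Sigma$, the subdifferential $\partial u(x)$ is a segment $[T^-(x),T^+(x)]$. With $s=\dist(x,\Gamma)$, as $x\to x_0$,
\begin{equation}\label{law}
|T^+(x)-T^-(x)|=\big(2\pi+o(1)\big)\sqrt{\frac{f(x_0)}{g(y_0)\,J}}\;\frac{s}{|\ln s|}.
\end{equation}
Here $J=\det(\partial_{\tau_i}T\cdot\tau_j)>0$ for an orthonormal basis $\{\tau_i\}$ of the tangent space of $\Gamma$ at $x_0$, and $J=1$ if $n=2$.
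\end{theorem}

\begin{remark}
The exponents in \eqref{expansion} depend on $W$ only through $k$. In the plane with $f=g=1$, the jump is asymptotic to $2\pi s/|\ln s|$, whatever the source, the polygon and the angle of the corner.
\end{remark}

\begin{remark}
For a planar polygon, Theorem \ref{thm-2} applies at every point of $\Gamma$; see Corollary \ref{cor}. For $n\ge3$ we do not treat points of the target where the complement is not convex, such as saddle vertices. We do not know whether $C^1$ can be improved to $C^{1,\beta}$ in Theorem \ref{thm-2}.
\end{remark}

The proof has two parts. We first show that at some scale the dual potential is close to a quadratic polynomial, in coordinates where $W$ is thin. For this we extend the monotonicity formula of Collins-Tong \cite{CT} to a non-convex cone. We exclude the other homogeneous blow-ups by an integral identity, of the same kind as the moment map obstruction of Collins-Firester-Tong \cite{CFT} for convex cones.

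We then linearize the equation to $\Delta w=-\chi_W$, in a weak form close to that of Goldman-Huesmann-Otto \cite{GHO}. The right side is resonant with the harmonic quadratic polynomials. We follow the projection onto these polynomials from scale to scale, as Andersson-Shahgholian-Weiss \cite{ASW} did for the unstable obstacle problem. In our case this gives an ordinary differential equation on $SL(n)$ which drives $W$ to a half-space of dimension $n-k+1$.

\section{Blow-ups at conical points}

We take $u$ to be Lipschitz on the closed convex hull of $\Omega$ and $+\infty$ outside. Its Legendre transform $v=u^*$ is then finite on $\R^n$. Monge-Amp\`ere equations are understood in the Alexandrov sense, and we write $q(y)=|y|^2/2$. The letters $c,C$ denote positive constants which may change from line to line.

The following facts are standard; see \cite{C1,F2}. We have $\det D^2u\ge c$ in $\Omega$ and $\det D^2v\ge c$ in $\Omega^*$. In any open set $O$ with $|\partial v(O)\setminus\Omega|=0$,
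\begin{equation}\label{eq-v}
\det D^2v=\rho\,\chi_{\Omega^*},\qquad \rho=\frac{g}{f(Dv)} .
\end{equation}
For $x\in\Omega$, the extreme points of $\partial u(x)$ lie in $\overline{\Omega^*}$, and $v$ is affine on $\partial u(x)$.

We also use two estimates for a convex function $w$ on a bounded convex domain $D$. Let $\frac12D$ be the dilation of $D$ about its barycenter. If $\operatorname{osc}_Dw\le h$, then by John's lemma
\begin{equation}\label{vol}
|\partial w(\tfrac12D)|\le Ch^n/|D|,\qquad\text{and so}\quad |D|\le Ch^{n/2}\ \text{ if }\det D^2w\ge c.
\end{equation}
If $w=0$ on $\partial D$, Alexandrov's estimate gives
$$|w(y)|^n\le C(\operatorname{diam}D)^{n-1}\dist(y,\partial D)\,|\partial w(D)|.$$

Assume \eqref{setup}, with $x_0=y_0=0$ and $u(0)=0$. Then $u,v\ge0$ and $\{v=0\}=\partial u(0)=\{0\}$. Hence the sections $S_h=\{v\le h\}$ shrink to the origin as $h\to0$.

\begin{lemma}\label{lem-sections}
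We have $\partial v(0)=\{0\}$. There are $C,\sigma>0$ such that, for small $h$,
\begin{equation}\label{sections}
C^{-1}h^{n/2}\le|S_h|\le Ch^{n/2},\qquad -S_h\subset CS_h,\qquad S_{h/2}\subset(1-\sigma)S_h .
\end{equation}
\end{lemma}

\begin{proof}
Set $U_h=\{u\le h\}$. A fixed dilation of $U_h$ about $0$ lies in $U_h\cap\Omega$, so $|U_h|\le Ch^{n/2}$ by \eqref{vol}. Set
$$Z_h=\{y\mid |x\cdot y|\le h\ \text{ for all }x\in U_h\},$$
and let $\|\cdot\|_h$ be the norm with unit ball $Z_h$. John's lemma gives $|Z_h|\ge ch^{n/2}$. If $h<u(x)<\infty$, then $hx/u(x)\in U_h$, so $x\cdot y\le u(x)$ for $y\in Z_h$. Therefore $Z_h\subset S_h$.

Claim: let $y\notin\Int W$ be near $0$, let $p\in\R^n$, and suppose that $w(z)=v(z)-p\cdot z$ satisfies $0\le w$ everywhere and $w\le2h$ on $Z_h\cup\{y\}$. Then $\|y\|_h\le C_0$.

Indeed, there is a closed half-space $H\ni y$ with $0\in\partial H$ whose interior misses $W$. The convex hull of $\{y\}\cup(Z_h\cap H)$ has its interior in $\Omega^*$, and its volume is at least $c(1+\|y\|_h)|Z_h|$. So \eqref{vol} proves the claim. It also gives $|Z_h|\le Ch^{n/2}$.

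Suppose $0\ne x'\in\partial v(0)$. One of the vectors $\pm x'$, say $e$, is not in $\Int W$. Choose $p\in\partial v(0)$ which maximizes $p\cdot e$. Then $w\ge0$, and $w(se)=o(s)$ as $s\downarrow0$. Since $\partial v(0)=\{u=0\}\subset U_h$, we have $w\le2h$ on $Z_h$. For any fixed $N$ and small $h$, the claim applies to $y=Nhe$. But $\|y\|_h\ge N|x'|^2$, which is a contradiction for large $N$. Thus $\partial v(0)=\{0\}$. In particular, \eqref{eq-v} holds near $0$, and $\rho(y)\to\rho_0=g(0)/f(0)$ as $y\to0$.

The claim with $p=0$ and convexity along rays give
$$v(y)\ge h\big(\|y\|_h/C_0-1\big)\qquad\text{for all }y\notin\Int W.$$
Let $y\in S_h$ and $x\in\partial v(y)$. For small $h$, the point $x$ and the set $\partial u(x)$ are near $0$. So $y$ is a convex combination of points of $\partial u(x)\setminus\Int W$. As $v$ is affine on $\partial u(x)$, the last inequality holds at $y$ too. Hence
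$$Z_h\subset S_h\subset2C_0Z_h .$$
This proves the first two statements in \eqref{sections}. Alexandrov's estimate for $v-h$, in coordinates where $Z_h$ is comparable to $B_1$, gives $S_{h/2}+cZ_h\subset S_h$. The third statement follows.
\end{proof}

The next lemma is the monotonicity formula of \cite{CT}, there proved for convex domains. We give a proof which needs no regularity of the solution. Set $\psi(s)=(1-s)_+^2$.

\begin{lemma}\label{lem-mono}
Let $K\ne\R^n$ be a closed convex cone. Let $w\ge0$ be a convex function on $\R^n$ with $w(0)=0$, with bounded sections, and with $\det D^2w=\chi_{\R^n\setminus K}$. Then
$$\Psi_w(h)=h^{-n/2}\int_{\R^n\setminus K}\psi\Big(\frac{y\cdot Dw}{h}\Big)dy$$
is non-increasing in $h>0$. If it is constant, then $w$ and $w^*$ are finite and homogeneous of degree two.
\end{lemma}

\begin{proof}
Let $\varphi\ge0$ be convex on $[0,R)$ with $\varphi(0)=0$. The function $p=r\varphi'$ is non-decreasing. We integrate the derivative of $r^n\psi(p/h)$ and drop its singular part, which is nonpositive. This gives
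\begin{equation}\label{ray}
n\int_0^R\psi(p/h)\,r^{n-1}dr\ge-\frac1h\int_0^R\psi'(p/h)\,(p+r^2\varphi'')\,r^{n-1}dr .
\end{equation}
If equality holds along a sequence $h\to\infty$, then $p$ is locally absolutely continuous, and either $R=\infty$ or $p(R-)=\infty$.

The domain $D$ of $w^*$ is a convex neighborhood of $0$, and $Dw$ pushes $\chi_{\R^n\setminus K}\,dy$ forward to $\chi_D\,dx$. At almost every $y\notin K$, the function $w$ has a Hessian $H$ with $\det H=1$. At such a point $w^*$ has the Hessian $H^{-1}$ at $x=Dw(y)$; see \cite[Appendix]{Mc}. Apply \eqref{ray} to $w$ on the rays in $\R^n\setminus K$, and to $w^*$ on all rays. Integrate over the directions and add. With $p=x\cdot y$, we get
$$2n\int_{\R^n\setminus K}\psi(p/h)\,dy\ge-\frac1h\int_{\R^n\setminus K}\psi'(p/h)\Big(4p+\big|H^{1/2}y-H^{-1/2}x\big|^2\Big)dy .$$
The integrands have bounded support, because $p\ge w(y)$. Therefore
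$$h\Psi_w'(h)\le\frac14h^{-\frac n2-1}\int_{\R^n\setminus K}\psi'(p/h)\big|H^{1/2}y-H^{-1/2}x\big|^2dy\le0 .$$

Suppose $\Psi_w$ is constant. Then $H^{-1}x=y$ almost everywhere, and equality holds in \eqref{ray} on almost every ray for all integers $h$. So the restriction $\varphi$ of $w^*$ to almost every ray has a locally absolutely continuous derivative, and $r\varphi''=\varphi'$. Thus $\varphi$ is a multiple of $r^2$ and $R=\infty$. By convexity, $w^*$ is finite and homogeneous of degree two. Hence $w$ is homogeneous as well.
\end{proof}

For $P\in GL(n)$ and $h>0$, write $v_{P,h}(z)=v(Pz)/h$. Let $\gamma$ be the standard Gaussian measure on $\R^n$. For a cone, it is the fraction of the unit ball which the cone occupies.

\begin{lemma}\label{lem-blowup}
There are $P_j\in GL(n)$ and $h_j>0$ with $\rho_0(\det P_j)^2=h_j^n$ such that $v_{P_j,h_j}\to q$ locally uniformly and
$$\gamma(P_j^{-1}W)+|P_j|+h_j|P_j^{-1}|\to0 .$$
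\end{lemma}

\begin{proof}
Let $\mathcal B$ be the set of limits $(w,K)$ of pairs $(v_{P_j,h_j},P_j^{-1}W)$ with $P_j\to0$ and $\rho_0(\det P_j)^2=h_j^n$. Here the functions converge locally uniformly in $\R^n$, and the cones converge locally in Hausdorff distance. Each such pair satisfies $\det D^2w=\chi_{\R^n\setminus K}$. The set $\mathcal B$ is closed under limits, and under the rescalings $(w_{P,h},P^{-1}K)$ with $(\det P)^2=h^n$.

{\it Step 1. $\mathcal B$ contains a homogeneous pair.} By \eqref{sections} and John's lemma, for small $h$ we can choose $P$ with $\rho_0(\det P)^2=h^n$ and $B_c\subset P^{-1}S_h\subset B_C$. The last inclusion in \eqref{sections} bounds $v_{P,h}$ on any given ball as $h\to0$. So a subsequence converges to a pair $(w_0,K_0)\in\mathcal B$, and $w_0$ satisfies \eqref{sections} for all $h>0$.

The function $\Psi_{w_0}$ is bounded by \eqref{sections}, so it has a finite limit at $0$. Blow up $w_0$ at the origin in the same way, and call the limit $(w,K)\in\mathcal B$. The gradients converge almost everywhere, and $\Psi_{(w_0)_{P,h}}(h')=\Psi_{w_0}(hh')$. Hence $\Psi_w$ is constant. By Lemma \ref{lem-mono}, $w$ and $w^*$ are finite and homogeneous of degree two. Thus both are positive away from $0$, and $w^*(Dw(y))=w(y)$.

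{\it Step 2. $|K|=0$.} Suppose not. Take $a\in\Int K$, and $b\ne0$ with $b\cdot y\ge0$ on $K$. The substitution $x=Dw(y)$ gives
\begin{align*}
0=\int_{\R^n}\partial_b\big((a\cdot x)e^{-w^*}\big)dx&=\int_{\R^n\setminus K}\big(a\cdot b-(a\cdot Dw)(b\cdot y)\big)e^{-w}dy\\
&=\int_{\R^n\setminus K}\partial_a\big((b\cdot y)e^{-w}\big)dy .
\end{align*}
The last integrand has integral zero over $\R^n$, hence also over $K$. Each line parallel to $a$ meets $K$ in a half-line which starts on $\partial K$. Integrating along these lines, we find $b\cdot y=0$ on $\partial K$. So $K=\{b\cdot y\ge0\}$. Then $b\cdot Dw^*\le0$ almost everywhere, and $w^*(b)\le0$. This is a contradiction.

{\it Step 3.} Now $\det D^2w=1$ in $\R^n$. By the J\"orgens-Calabi-Pogorelov theorem, which holds for Alexandrov solutions \cite{F2}, $w$ is a quadratic form. After a linear map of determinant one, $w=q$. This gives $P_j,h_j$ with $\gamma(P_j^{-1}W)\to0$. Finally, for large $j$,
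$$h_jP_j^{-T}B_{1/2}\subset h_jP_j^{-T}\partial v_{P_j,h_j}(B_1)=\partial v(P_jB_1),$$
and the last set shrinks to $0$.
\end{proof}

\section{Asymptotic Expansions}

For a closed convex cone $W$, define the symmetric trace-free matrix
$$M(W)=\int_W(z\otimes z-I)\,d\gamma(z).$$
If $B$ is symmetric, trace-free and small, a change of variables gives
\begin{equation}\label{gauss}
\begin{split}
\gamma(e^{B/2}W)&=\gamma(W)-\tfrac12\tr\big(BM(W)\big)+O\big(|B|^2\gamma(W)\big),\\
M(e^{B/2}W)&=M(W)+O\big(|B|\gamma(W)\big).
\end{split}
\end{equation}
The convex set $W\cap B_1$ lies in a slab $\{|e\cdot z|\le C\gamma(W)^{1/n}\}$ with $|e|=1$. If $\gamma(W)$ is small, this implies $M(W)e\cdot e\le-\gamma(W)/2$, and so
\begin{equation}\label{M}
\gamma(W)/2\le|M(W)|\le C\gamma(W).
\end{equation}

Theorem \ref{thm-1} will follow from a local statement. Set $\kappa=2/3$ if $k=2$, and $\kappa=1/(n+2)$ otherwise.

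\begin{theorem}\label{thm-local}
There is $\delta=\delta(n,\alpha)>0$ with the following property. Let $v$ be convex in $B_2$, with $v(0)=0$, $0\in\partial v(0)$ and $\det D^2v=\rho\chi_{B_2\setminus W}$. Assume
$$|\rho(y)-1|\le\delta\big(|y|^\alpha+|Dv(y)|^\alpha\big)\ \text{ a.e.},\qquad|v-q|\le\delta,\qquad\gamma(W)\le\delta .$$
Then there is a continuous, piecewise smooth path $G:[0,\infty)\to SL(n)$ with $G(0)=I$ such that, for $t\ge t_0$,

$\mathrm{(a)}$ $G'=\frac12\big(M(GW)+R\big)G$, where $R$ is symmetric and $|R|\le Ct^{-1-\kappa}$;

$\mathrm{(b)}$ $C^{-1}\le t\,\gamma(GW)\le C$;

$\mathrm{(c)}$ $V_t(z)=e^{2t}v(e^{-t}G^{-1}z)$ satisfies $|p-z|\le Ct^{-\kappa}$ for $|z|\le2$ and $p\in\partial V_t(z)$.

Moreover $|G(t)^{\pm1}|\le e^{t/2}$ for all $t$. The constants $t_0,C$ depend only on $n,\alpha,\gamma(W)$. For fixed $W$, the matrix $G(t)$ depends continuously on $t$ and on $v\in C(B_2)$.
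\end{theorem}

By (c) and the bound on $G^{\pm1}$, such a function satisfies
\begin{equation}\label{tip}
\partial v(0)=\{0\},\qquad\{v=0\}=\{0\}.
\end{equation}

We begin with the linearization at a single scale.

\begin{lemma}\label{lem-linear}
Let $v$ be convex in $B_1$ with $\det D^2v=\rho\chi_{B_1\setminus N}$, where $|\rho-1|\le\eta$ and $|N|\le\varepsilon$. Set $w=v-q$ and $m=\|w\|_{L^1(B_1)}+\varepsilon+\eta$. Let $\kappa=1/(n+2)$. For each $r<1$ there are $m_0,C$, depending on $n$ and $r$, such that $m\le m_0$ implies

$\mathrm{(i)}$ $|p-y|\le Cm^\kappa$ for $y\in B_r$ and $p\in\partial v(y)$;

$\mathrm{(ii)}$ $\big|\int w\Delta\varphi+\int_N\varphi\big|\le C\|\varphi\|_{C^2}(\eta+m^{1+\kappa})$ for $\varphi\in C_c^2(B_r)$;

$\mathrm{(iii)}$ $\|w-H\|_{L^1(B_r)}\le C(\varepsilon+\eta+m^{1+\kappa})$ for some $H$ harmonic in $B_r$.

If $N$ also lies in a slab of width $2\varepsilon$, the same holds with $\kappa=2/3$.
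\end{lemma}

\begin{proof}
All estimates are interior, and we use them on any ball of radius less than one. Fix $r<r_1<r_2<1$.

{\it Step 1.} Subtract from $v$ the tangent plane of $q$ at $y\in B_r$. The result is a convex function whose absolute value has mean at most $C(ms^{-n}+s^2)$ over $B_s(y)$. Taking $s=m^{1/(n+2)}$, we get
\begin{equation}\label{rough}
|w|\le Cm^{\frac2{n+2}},\qquad|Dw|\le Cm^{\frac1{n+2}}\qquad\text{in }B_r .
\end{equation}
This is (i).

{\it Step 2.} By the inequality of arithmetic and geometric means,
$$\mu=\Delta w+n\chi_N+n\eta$$
is a nonnegative measure. Testing with a cutoff function gives $|\Delta w|(B_{r_2})\le Cm$. An integration by parts then yields
\begin{equation}\label{energy}
E:=\int_{B_{r_1}}|Dw|^2\le Cm\sup_{B_{r_2}}|w| .
\end{equation}
By \eqref{rough}, $B_r\subset\partial v(B_{r_1})$. So for $\varphi\in C^2_c(B_r)$,
$$\int\varphi=\int_{B_{r_1}\setminus N}\varphi(y+Dw)\,\rho\,dy .$$
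Expanding $\varphi(y+Dw)$ to first order, we obtain
\begin{equation}\label{weak}
\Big|\int w\Delta\varphi+\int_N\varphi\Big|\le C\|\varphi\|_{C^2}\Big(\eta+E+\int_{N\cap B_{r_1}}|Dw|\Big).
\end{equation}
Now (ii) follows from \eqref{rough} and \eqref{energy}. With a cutoff function in \eqref{weak}, on slightly larger balls, we get $\mu(B_r)\le C(\varepsilon+\eta+E)$. The same bound then holds for $|\Delta w|(B_r)$. Let $H$ be $w$ minus the Newtonian potential of $\chi_{B_r}\Delta w$. Then
\begin{equation}\label{harm}
\|w-H\|_{L^1(B_r)}\le C(\varepsilon+\eta+E),
\end{equation}
which gives (iii).

{\it Step 3.} Suppose $N$ lies in a slab of width $2\varepsilon$. We show that every harmonic function $H$ in $B_{r_2}$ satisfies
\begin{equation}\label{sup}
\sup_{B_r}|w-H|\le C\big(\|w-H\|_{L^1(B_{r_2})}+\varepsilon+\eta+\|DH\|^2_{L^\infty(B_{r_2})}\big).
\end{equation}
There is a function $\phi$ of one variable with $0\le\phi\le C\varepsilon$ in $B_1$, whose Laplacian is the characteristic function of the slab. Then $w-H+n\phi+\eta q$ is subharmonic. This bounds $w-H$ from above.

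For the lower bound, set $\hat v(x)=\max_{y\in\overline{B_{r_2}}}(x\cdot y-v(y))$ for $x\in B_{r_1}$. By \eqref{rough} the maximum is attained in $B_{r_2}$. So $\det D^2\hat v\ge(1+\eta)^{-1}$, and $\Delta\hat v\ge n(1-\eta)$. Set $\omega=\hat v-q+H$. Then $\omega+\eta q$ is subharmonic, and $\omega\ge H-w$. At a point $x=Dv(y)\in B_{r_1}$,
$$\omega(x)=H(x)-w(y)-\tfrac12|x-y|^2\le(H-w)(y)+\tfrac12\|DH\|_{L^\infty}^2 .$$
Since $\det D^2v\le1+\eta$, the integral of $\omega_+$ over $B_{r_1}$ is bounded by the right side of \eqref{sup}. The mean value inequality completes the proof of \eqref{sup}.

Taking $H=0$ gives $|w|\le Cm$ in the interior, and so $E\le Cm^2$. Next take $H$ from \eqref{harm}. In the interior we then have
\begin{equation}\label{fine}
\|H\|_{C^2}\le Cm,\qquad|w-H|\le C(\varepsilon+\eta+m^2).
\end{equation}
Let $y\in B_r$, $s=m^{1/3}$ and $\tilde w(z)=s^{-2}w(y+sz)$. The function $q+\tilde w$ satisfies the same hypotheses, with $\tilde\varepsilon\le Cm^{2/3}$ and $\tilde m\le Cm^{1/3}$. By \eqref{fine} there is $\tilde H$ with
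$$\|\tilde H\|_{C^2}\le Cm^{1/3},\qquad|\tilde w-\tilde H|\le Cm^{2/3}\qquad\text{in }B_{1/2}.$$
Since $\tilde w-\tilde H+2q$ is convex, its subgradients at $0$ are $O(m^{1/3})$. This proves (i) with $\kappa=2/3$. Then (ii) and (iii) follow from \eqref{weak} and \eqref{harm}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-local}]
Fix a radial function $\zeta\in C_c^\infty(B_{1/2})$ with integral one. For $0<\theta\le1$, set $\zeta_\theta=\theta^{-n}\zeta(\cdot/\theta)$ and
$$\Pi_\theta(w)=\text{the trace-free part of }\int w\,D^2\zeta_\theta .$$
Thus $\Pi_\theta$ vanishes on $q$ and on affine functions, and $\Pi_\theta(H)=D^2H(0)$ for harmonic $H$.

Let $F\in C_c^\infty(B_{1/2})$ be the radial solution of $\Delta F=\zeta_\theta-\zeta$. Let $F^\circ$ be the trace-free part of $D^2F$, and set $\tau=\ln(1/\theta)$. Then
\begin{equation}\label{resonance}
\Pi_\theta(w)-\Pi_1(w)=\int w\,\Delta F^\circ,\qquad-\int_WF^\circ=\tau M(W).
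\end{equation}
To check the second identity, write $F^\circ=(F''-F'/r)(\omega\otimes\omega-I/n)$ in polar coordinates $(r,\omega)$. Then note that
$$-\int_0^\infty\Big(F''-\frac{F'}r\Big)r^{n-1}dr=\frac n{|\mathbb S^{n-1}|}\int_0^\infty\Big(\int_{B_{r/\theta}\setminus B_r}\zeta\Big)\frac{dr}r=\frac{n\tau}{|\mathbb S^{n-1}|}.$$

We will choose $\theta\le1/8$, then a small number $m_*$, and finally $\delta$.

{\it Step 1. One step of the iteration.} Start with $v_0=v$ and $G_0=I$. Suppose $v_j$ differs from $\theta^{-2j}v(\theta^jG_j^{-1}z)$ by an affine function. Set $W_j=G_jW$, so that $\det D^2v_j=\rho_j\chi_{B_1\setminus W_j}$ in $B_1$. Write
$$w_j=v_j-q,\qquad d_j=\|w_j\|_{L^1(B_1)},\qquad\varepsilon_j=\gamma(W_j),\qquad\eta_j=\|\rho_j-1\|_{L^\infty},$$
and $m_j=d_j+\varepsilon_j+\eta_j$. If $k=2$, then $W_j$ is a dihedral angle of opening $2\pi\varepsilon_j$, and the slab case of Lemma \ref{lem-linear} applies.

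Suppose $m_j\le m_*$. Let $H_j$ be given by Lemma \ref{lem-linear} with $r=3/4$, and let $\ell_j$ be its tangent plane at $0$. Define
$$B_j=\Pi_\theta(w_j),\qquad G_{j+1}=e^{B_j/2}G_j,\qquad v_{j+1}(z)=\theta^{-2}(v_j-\ell_j)(\theta e^{-B_j/2}z).$$
Then $|B_j|\le C_\theta m_j$, and
\begin{equation}\label{next}
w_{j+1}(z)=\tfrac12(e^{-B_j}-I)z\cdot z+\theta^{-2}(w_j-\ell_j)(\theta e^{-B_j/2}z).
\end{equation}
We have $|B_j-D^2H_j(0)|\le C_\theta\|w_j-H_j\|_{L^1}$, and $|D^3H_j|\le Cm_j$ in $B_{1/2}$. So the quadratic terms in \eqref{next} cancel to first order, and
$$d_{j+1}\le C(n)\theta m_j+C_\theta(\varepsilon_j+\eta_j+m_j^{1+\kappa}).$$
Fix $\theta$ with $C(n)\theta\le1/8$. For $m_*$ small,
\begin{equation}\label{decay}
d_{j+1}\le\tfrac14d_j+C(\varepsilon_j+\eta_j).
\end{equation}
Applying $\Pi_1$ to \eqref{next} gives
$$\Pi_1(w_{j+1})=-B_j+\Pi_\theta(w_j)+O(m_j^2)=O(m_j^2).$$
Also $\Pi_1(w_0)=O(\delta)$. By \eqref{resonance} and Lemma \ref{lem-linear}(ii),
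\begin{equation}\label{drift}
B_j=\tau M(W_j)+O\big(\eta_j+m_j^{1+\kappa}+m_{j-1}^2\big),
\end{equation}
where $m_{-1}^2$ stands for $\delta$.

{\it Step 2. The iteration does not stop.} We have $m_0\le C\delta$. Suppose $m_i\le m_*$ for all $i\le j$. For $m_*$ small, we have $|G_i^{\pm1}|\le\theta^{-i/2}$ for $i\le j+1$. By \eqref{gauss}, also $\frac34\le\varepsilon_{i+1}/\varepsilon_i\le\frac43$ for $i\le j$.

Let $1\le i\le j+1$, $z\in B_1$ and $y=\theta^iG_i^{-1}z$. Then $|y|\le\theta^{i/2}$. We can write $y=\theta^{i-1}G_{i-1}^{-1}z'$ with $z'\in B_{1/2}$. Since $0\in\partial v(0)$, there is $p\in\partial v_{i-1}(0)$ such that
$$|Dv(y)|=\theta^{i-1}\big|G_{i-1}^T(Dv_{i-1}(z')-p)\big|\le C\theta^{i/2}.$$
Hence $\eta_i\le C\delta\beta^i$, where $\beta=\max\{1/2,\theta^{\alpha/2}\}<1$. Iterating \eqref{decay}, we get
\begin{equation}\label{m}
m_i\le C(\varepsilon_i+\delta\beta^i),\qquad i\le j+1 .
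\end{equation}
So for $i\le j$, \eqref{drift} becomes
\begin{equation}\label{drift2}
B_i=\tau M(W_i)+O(\varepsilon_i^{1+\kappa}+\delta\beta^i).
\end{equation}
These constants do not grow when $m_*$ is decreased. For $m_*$ small, \eqref{gauss}, \eqref{M} and \eqref{drift2} give
\begin{equation}\label{eps}
1-C\varepsilon_i-C\delta\beta^i\le\frac{\varepsilon_{i+1}}{\varepsilon_i}\le1-c\varepsilon_i+C\delta\beta^i .
\end{equation}
For $\delta$ small, this implies $\varepsilon_{j+1}\le2\delta$. Then $m_{j+1}\le C\delta\le m_*$ by \eqref{m}, and the induction continues.

{\it Step 3.} By \eqref{eps},
$$(1-C\delta\beta^j)\,\varepsilon_j^{-1}+c\le\varepsilon_{j+1}^{-1}\le(1+C\delta\beta^j)\,\varepsilon_j^{-1}+C.$$
So $\varepsilon_j$ is comparable to $1/(1+j)$, and $m_j\le C/(1+j)$. Define
$$G(t)=\exp\Big(\frac{t-j\tau}{2\tau}B_j\Big)G_j\qquad\text{for }j\tau\le t\le(j+1)\tau .$$
Then (a) and (b) follow from \eqref{drift2} and \eqref{gauss}, and $|G(t)^{\pm1}|\le e^{t/2}$.

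For $(j+1)\tau\le t\le(j+2)\tau$, we have
$$V_t(z)=\lambda^{-2}\big(v_j(\lambda Qz)-v_j(0)-p\cdot\lambda Qz\big),$$
where $\lambda\in[\theta^2,\theta]$, $Q=I+O(1/j)$ and $p\in\partial v_j(0)$. So Lemma \ref{lem-linear}(i) gives (c). Finally, $B_j$ equals $\Pi_\theta$ applied to $\theta^{-2j}v(\theta^jG_j^{-1}\cdot)$. By induction it depends continuously on $v$.
\end{proof}

Next we solve the equation for $G$.

\begin{lemma}\label{lem-ODE}
Let $G$ satisfy $\mathrm{(a)}$ and $\mathrm{(b)}$. Then there are an invertible matrix $G_\infty$ and orthogonal matrices $Q(t)$ such that, as $t\to\infty$,
$$G(t)=Q(t)(I+o(1))\,t^\Lambda G_\infty,\qquad\Lambda=\operatorname{diag}\Big(0_{n-k},\ \frac1k,\ -\frac1{k(k-1)}I_{k-1}\Big).$$
\end{lemma}

\begin{proof}
Write $M=M(GW)$, $S=M+R$, $\varepsilon=\gamma(GW)$ and $L_t=G(t)L$. For $a\in W\setminus L$, let $\bar a(t)$ be the orthogonal projection of $Ga$ onto $L_t^\perp$. Since $\bar a'-\frac12S\bar a\in L_t$, we have
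\begin{equation}\label{bar}
(\bar a_1\cdot\bar a_2)'=S\bar a_1\cdot\bar a_2 .
\end{equation}

{\it Step 1. The cone shrinks to a ray modulo $L_t$.} The cone $GW\cap L_t^\perp$ contains no line and has dimension $k\ge2$. Let $\Phi(t)\in(0,\pi)$ be the largest angle between two of its unit vectors, attained by $e_1,e_2$. Set
$$\nu_1=\frac{e_2-e_1\cos\Phi}{\sin\Phi},\qquad\nu_2=\frac{e_1-e_2\cos\Phi}{\sin\Phi}.$$
The function $\Phi$ is locally Lipschitz. By \eqref{bar}, for almost every $t$,
\begin{equation}\label{angle}
\Phi'=-\tfrac12(Se_1\cdot\nu_1+Se_2\cdot\nu_2)=-\tfrac12\sin\Phi\,(Se\cdot e-Se_\perp\cdot e_\perp).
\end{equation}
Here $e$ and $e_\perp$ are the unit vectors along $e_1+e_2$ and $e_1-e_2$. The contribution of $R$ to \eqref{angle} is at most $|R|\sin\Phi$ in absolute value.

By the maximality of the angle, $z\cdot\nu_1\ge0$ on $GW$. Let $z'$ lie in the projection $W'$ of $GW$ onto $e_1^\perp$. Then $z'+se_1\in GW$ on a half-line with a finite endpoint $s_0(z')$. Integrating in $s$, we find
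$$Me_1\cdot\nu_1=(2\pi)^{-n/2}\int_{W'}(z'\cdot\nu_1)\,e^{-(|z'|^2+s_0(z')^2)/2}\,dz'\ge0 .$$
The same holds for $Me_2\cdot\nu_2$. So $(\ln\tan\frac\Phi2)'\le|R|$. As $R$ is integrable, $\Phi\le\Phi_0$ for some $\Phi_0\in(\pi/2,\pi)$.

It follows that $s_0(z')\ge-|z'||\cot\Phi_0|$. Hence $|s_0|\le C$ on the projection of $GW\cap B_1$, and
$$Me_1\cdot\nu_1\ge c\int_{GW\cap B_1}z\cdot\nu_1\,dz\ge c\,\varepsilon\sin\Phi .$$
For the last inequality, restrict the integral to the subset $\frac12e_2+\frac12(GW\cap B_1)$. Thus $(\ln\tan\frac\Phi2)'\le-c/t+|R|$ by (b). So $\Phi\le Ct^{-\sigma}$ for some $\sigma\in(0,\kappa)$.

{\it Step 2.} Fix $a\in W\setminus L$ and set $e_a=\bar a/|\bar a|$. Let $\pi_t$ be the orthogonal projection onto $L_t^\perp$. By Step 1,
$$M=\varepsilon\big(k\,e_a\otimes e_a-\pi_t+O(t^{-\sigma})\big).$$
By \eqref{gauss}, $\varepsilon'=-\frac12\tr(SM)$. Hence $(1/\varepsilon)'=\frac12k(k-1)+O(t^{-\sigma})$, and
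$$\tfrac12S=\frac{k\,e_a\otimes e_a-\pi_t}{k(k-1)\,t}+O(t^{-1-\sigma}).$$

Let $E$ be an invertible matrix whose first $n-k$ columns span $L$ and whose next column is $a$. Write $GE=QU$, with $Q$ orthogonal and $U$ upper triangular with positive diagonal. Then
$$Q^TQ'+U'U^{-1}=\tfrac12Q^TSQ=\Lambda/t+O(t^{-1-\sigma}).$$
The matrix $Q^TQ'$ is antisymmetric and $U'U^{-1}$ is upper triangular. Therefore $Q^TQ'=O(t^{-1-\sigma})$, and
$$U'=\big(\Lambda/t+O(t^{-1-\sigma})\big)U .$$
By Levinson's theorem \cite[Theorem 1.3.1]{Ea}, an integrable perturbation of the real diagonal system $U'=\Lambda U/t$ has a fundamental matrix $(I+o(1))t^\Lambda$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-1}]
Take $P=P_j$ and $h=h_j$ from Lemma \ref{lem-blowup}. The density of $v_{P,h}$ is
$$\frac{g(Pz)}{g(0)}\cdot\frac{f(0)}{f(hP^{-T}Dv_{P,h}(z))}.$$
So for large $j$, Theorem \ref{thm-local} applies to $v_{P,h}$ and the cone $P^{-1}W$. The form of \eqref{expansion} is not affected by this rescaling, and we write $v$ for $v_{P,h}$ and $u$ for its Legendre transform.

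By (c), $V_t\to q$ uniformly in $B_2$. Hence
$$V_t^*(z)=e^{2t}u(e^{-t}G^Tz)\to q(z)\qquad\text{uniformly for }|z|\le1 .$$
Given a small $x\ne0$, choose $t$ with $|e^tG(t)^{-T}x|=1$. By Lemma \ref{lem-ODE}, $t=-(1+o(1))\ln|x|$, and
$$u(x)=\frac{1+o(1)}2|G^{-T}x|^2=\frac{1+o(1)}2\big|t^{-\Lambda}G_\infty^{-T}x\big|^2 .$$
This is \eqref{expansion}, with $(\xi'',\xi_1,\xi')=G_\infty^{-T}x$.
\end{proof}

\section{Regularity of the singular set in polygons and polyhedra}

We now use Theorem \ref{thm-local} along a reentrant edge to describe $\Sigma$. We need one lemma, a local form of the strict convexity argument of Caffarelli \cite{C2}. See also \cite{CM}, and \cite[Section 3]{CLL} for the planar case.

\begin{lemma}\label{lem-segment}
Let $x\in\Omega$, and let $p$ be an extreme point of $K=\partial u(x)$. Suppose that $\Omega^*\cap B_r(p)$ is convex and that \eqref{eq-v} holds in $B_r(p)$. Then $K\cap\overline{\Omega^*}$ contains no segment with an endpoint at $p$.
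\end{lemma}

\begin{proof}
Suppose there is such a segment, and take $y\ne p$ on it close to $p$. The graph of $v$ contains no line. So by \cite{C2}, for each $h>0$ there is an affine function $\ell$ with $\ell(y)=v(y)+h$, such that $Z=\{v<\ell\}$ is bounded and has barycenter $y$. Then $y-(Z-y)/n\subset Z$, and $0<\ell-v\le(n+1)h$ in $Z$.

Let $z$ be a limit of points of $Z$ as $h\to0$. Then $v$ is affine on the segment from $z$ to $y-(z-y)/n$, so this segment lies in $K$. Since $p$ is extreme, it follows that $Z\subset B_r(p)$ if $y$ is close enough to $p$ and $h$ is small. By the convexity of $\Omega^*\cap B_r(p)$ and \eqref{vol},
$$|\partial v(Z)|\le C|\partial v(\tfrac12Z)|\le Ch^n/|Z| .$$
So in coordinates where $Z$ is comparable to $B_1$, Alexandrov's estimate gives
\begin{equation}\label{alex}
\ell-v\le Ch\dist(\cdot,\partial Z)^{1/n}.
\end{equation}

The line through $p$ and $y$ meets $Z$ in an interval $(z_1,z_2)$, with $z_1$ on the side of $p$. Limits of $z_1$ lie in $K$, so $|z_1-y|\le(1+o(1))|p-y|$. Also $|z_2-y|\le n|z_1-y|$, so $z_2$ lies on the given segment. The function $\ell-v$ is affine on $[p,z_2]$, equals $h$ at $y$, and vanishes at $z_2$. Hence $(\ell-v)(p)\ge h$. Thus $p\in Z$ and $|z_1-p|/|z_1-z_2|\to0$. This contradicts \eqref{alex}.
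\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-2}]
Let $x_0=y_0=0$ and $u(0)=0$. The two faces of $W$ are $F_\pm=L+[0,\infty)a_\pm$, with unit vectors $a_\pm\in L^\perp$. By Lemma \ref{lem-sections}, $\partial v(y)$ is near $0$ for $y$ near $0$, and \eqref{eq-v} holds there.

{\it Step 1. Uniform estimates along the edge.} Fix $P=P_j$ and $h=h_j$ from Lemma \ref{lem-blowup}, with $j$ large. Let $y\in L$ be near $0$, and let $x\in\partial v(y)$. Choose $\lambda>0$ with $g(y)\lambda^{2n}(\det P)^2=f(x)h^n$, so that $\lambda$ is near $1$. Then
$$h^{-1}\big(v(y+\lambda Pz)-v(y)-x\cdot\lambda Pz\big)$$
satisfies the hypotheses of Theorem \ref{thm-local} with the cone $P^{-1}W$. By \eqref{tip}, $v$ is differentiable at $y$. The map $X(y)=Dv(y)$ is therefore continuous on $L$ near $0$, and
\begin{equation}\label{single}
\partial u(X(y))=\{y\}.
\end{equation}

We return to the original coordinates, replacing $G(t)$ by $\sqrt h\,G(t+\frac12\ln h)(\lambda P)^{-1}$. The new matrices $G=G(t;y)$ are continuous in $(t,y)$, and $(\det G)^2=\rho(y)=g(y)/f(X(y))$. For $t\ge t_0$ they satisfy (a) and (b) with $\kappa=2/3$, and
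\begin{equation}\label{grad}
\partial v(y+e^{-t}G^{-1}z)\subset X(y)+e^{-t}G^T\big(z+B_{Ct^{-2/3}}\big)\qquad\text{for }|z|\le2 .
\end{equation}
All constants, and all error terms as $t\to\infty$ below, are uniform in $y$.

{\it Step 2. The limit frame.} We use the notation of Lemma \ref{lem-ODE}, with $e_1,e_2$ equal to $e_\pm=\bar a_\pm/|\bar a_\pm|$. Now $\Phi=2\pi\gamma(GW)$, and
$$M=\frac{\sin\Phi}{2\pi}(e\otimes e-e_\perp\otimes e_\perp).$$
By \eqref{angle}, $(\cot\Phi)'=\frac1{2\pi}+O(t^{-2/3})$. Hence
\begin{equation}\label{Phi}
\Phi=\frac{2\pi}t+O(t^{-5/3}),\qquad|S|\le\frac1t+O(t^{-5/3}),\qquad|G^{\pm1}|\le C\sqrt t .
\end{equation}
By \eqref{bar}, $(\ln|\bar a_\pm|)'=\frac1{2t}+O(t^{-5/3})$. So $|\bar a_\pm|/\sqrt t$ have positive limits. The vector $G^Te$ is orthogonal to $L$, and $G^Te\cdot a_\pm=|\bar a_\pm|\cos(\Phi/2)$. Therefore
\begin{equation}\label{b}
G^Te=\sqrt t\,(b+o(1)),\qquad0\ne b\in L^\perp .
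\end{equation}

For $l\in L$ we have $MGl=0$. So $(Gl)'=\frac12RGl$, and $|Gl|$ is comparable to $|l|$. Moreover $(G^TGl)'=G^TRGl=O(t^{-7/6}|l|)$. Thus there is a linear map $A:L\to\R^n$ with
\begin{equation}\label{A}
G^TGl=Al+O(t^{-1/6}|l|),\qquad Al\cdot l\ge c|l|^2 .
\end{equation}
In particular $b\notin AL$. Let $b^\perp\ne0$ be the component of $b$ orthogonal to $AL$.

Let $l_1,\dots,l_{n-2}$ be an orthonormal basis of $L$. For every vector $\xi$,
$$\det(\xi,G^Te,G^TGl_1,\dots,G^TGl_{n-2})=\pm\sqrt\rho\;|Gl_1\wedge\dots\wedge Gl_{n-2}|\;\xi\cdot G^{-1}e_\perp ,$$
with a sign independent of $t$. By \eqref{b} and \eqref{A},
\begin{equation}\label{nu}
G^{-1}e_\perp=\sqrt t\,(\nu+o(1)),\qquad|\nu|=\frac{|b^\perp|\,|Al_1\wedge\dots\wedge Al_{n-2}|}{\sqrt{\rho\det(Al_i\cdot l_j)}},
\end{equation}
where $\nu$ is orthogonal to $b$ and to $AL$. As uniform limits, $b$, $A$ and $\nu$ are continuous in $y$.

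We also note that $G^{-1}$ is uniformly bounded on $\R e+L_t$. This is clear on $L_t$. Further, $\bar a_\pm=G(a_\pm+l)$ with $|l|\le C|Ga_\pm|\le C\sqrt t$, so $G^{-1}e_\pm$ are bounded.

{\it Step 3. Proof of $\mathrm{(i)}$.} Let $x$ be near $0$, so that $K=\partial u(x)$ is near $0$. If $K$ meets $L$, it is a single point by \eqref{single}. Suppose $K$ is not a point. By Lemma \ref{lem-segment}, no extreme point of $K$ lies in $\Omega^*$, and each of $F_\pm\setminus L$ contains at most one. Hence
\begin{equation}\label{chord}
\partial u(x)=[y_-,y_+],\qquad y_\pm=T^\pm(x)\in F_\pm\setminus L,\qquad\text{for }x\in\Sigma .
\end{equation}

If points of $\Sigma$ converge to $x\notin\Sigma$, then both endpoints converge to $T(x)$. So $T(x)\in F_+\cap F_-=L$. Conversely, a point of $\Int W$ near $y\in L$ lies in $\partial u(x)$ for some $x$ near $X(y)$. This $x$ is in $\Sigma$, because $T(\Omega\setminus\Sigma)\subset\overline{\Omega^*}$. Thus $\Gamma=X(L)$ near $0$.

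For small $l\in L$, take $t=-\ln|l|-C_1$, with $C_1$ so large that $|e^tGl|\le2$. By \eqref{grad}, \eqref{Phi} and \eqref{A},
$$X(y+l)-X(y)=A(y)l+O\big(|l|\,\big|\ln|l|\big|^{-1/6}\big).$$
So $X$ is $C^1$ with injective differential $A$, and its inverse is $T|_\Gamma$. This proves (i). It also shows that $J=\det(Al_i\cdot l_j)/|Al_1\wedge\dots\wedge Al_{n-2}|^2$ at $y=0$. By \eqref{nu},
\begin{equation}\label{J}
|\nu(0)|=|b^\perp(0)|\big/\sqrt{\rho_0J}.
\end{equation}

{\it Step 4. Proof of $\mathrm{(iii)}$.} Let $x\in\Sigma$ be near $0$. Write $y_+=y+\sigma a_+$ with $y\in L$ and $\sigma>0$, and use the matrices $G(t;y)$. Choose $t\geq t_0$ with $e^t\sigma|\bar a_+|=1$. Then $t\to\infty$ as $\sigma\to0$. Set $z_\pm=e^tG(y_\pm-y)$.

By \eqref{A}, $Ga_+\cdot Gl=O(|l|)$ for $l\in L$. So the component of $Ga_+$ in $L_t$ is bounded, and
$$z_+=e_++O(t^{-1/2})=e+O(t^{-1/2}).$$
Since $x\in\partial v(y_+)$, \eqref{grad} and \eqref{b} give
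\begin{equation}\label{position}
x-X(y)=e^{-t}\sqrt t\,\big(b(y)+o(1)\big).
\end{equation}

The same $x$ is a subgradient of $v$ at every point of $[y_-,y_+]$. So \eqref{grad} also gives $|z_+-z_-|\le Ct^{-2/3}$. The projections of $z_+$ and $z_-$ onto $L_t^\perp$ are $e_+$ and $(1+o(1))e_-$. By \eqref{Phi},
$$(z_+-z_-)\cdot e_\perp=(2+o(1))\sin\frac\Phi2=\frac{2\pi+o(1)}t .$$
The rest of $z_+-z_-$ lies in $\R e+L_t$, where $G^{-1}$ is bounded. Its size is $O(t^{-2/3})=o(t^{-1/2})$. By \eqref{nu},
\begin{equation}\label{jump}
y_+-y_-=\frac{2\pi e^{-t}}{\sqrt t}\big(\nu(y)+o(1)\big).
\end{equation}
Now let $x\to0$. Since $\Gamma$ is $C^1$, \eqref{position} gives $s=e^{-t}\sqrt t\,(|b^\perp(0)|+o(1))$. Hence $|\ln s|=(1+o(1))t$. Then \eqref{law} follows from \eqref{jump} and \eqref{J}.

{\it Step 5. Proof of $\mathrm{(ii)}$.} Near a point $x\in\Sigma$ we argue as in \cite{KM}. For small $r$, the sets $D_\pm=\overline{\Omega^*}\cap\overline{B_r(y_\pm)}$ are disjoint half-balls. By \eqref{chord}, $v$ is strictly convex on each of them. So the functions
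$$u_\pm(x')=\max_{y'\in D_\pm}\big(x'\cdot y'-v(y')\big)$$
are $C^1$. For $x'$ near $x$, the extreme points of $\partial u(x')$ lie in $D_+\cup D_-$, and so $u=\max\{u_+,u_-\}$. Hence $\Sigma=\{u_+=u_-\}$ near $x$. This is a $C^1$ hypersurface with normal $y_+-y_-$. By \eqref{jump}, its normal direction tends to that of $\nu(y)$ at each point $X(y)\in\Gamma$.

It remains to see that $\Sigma$ has only one sheet at $\Gamma$. Choose $C^1$ coordinates $(\xi_1,\xi_2,\xi'')$ near $0$ with $\Gamma=\{\xi_1=\xi_2=0\}$, such that $\partial_{\xi_1}=b(0)$ and $\partial_{\xi_2}=\nu(0)$ at the origin. Let $\mathcal Q=\{|\xi_1|,|\xi_2|,|\xi''|<r\}$ with $r$ small. By \eqref{position}, $\Sigma\cap\mathcal Q\subset\{|\xi_2|<\xi_1/2\}$. Its tangent planes are close to $\{\xi_2=0\}$, and $\Sigma\cup\Gamma$ is closed in $\mathcal Q$.

So the projection of $\Sigma\cap\mathcal Q$ to the convex set $\{0<\xi_1<r,\ |\xi''|<r\}$ is a proper local diffeomorphism. Therefore $\Sigma\cap\mathcal Q$ is a finite disjoint union of graphs over this set. Each graph has $0$ in its closure.

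For small $r'$, the set $\partial v(B_{r'}\cap\Int W)$ lies in $\Sigma\cap\mathcal Q$. It is connected, since $\partial v$ is upper semicontinuous with convex values. By \eqref{chord} it contains all points of $\Sigma$ near $0$. So there is exactly one graph. The function defining it and its gradient extend continuously to $\{\xi_1=0\}$. This proves (ii).
\end{proof}

We call a bounded domain \emph{polyhedral} if its boundary is a compact piecewise linear hypersurface and the domain lies locally on one side of it. Away from the faces of dimension at most $n-3$, it is locally convex, except along its reentrant edges.

\begin{cor}\label{cor}
Let $\Omega^*$ be polyhedral. Suppose that $n=2$ or that $\Omega$ is convex. Then at every $x_0\in\Gamma$, either $T(x_0)$ lies on a face of dimension at most $n-3$, or the conclusions of Theorem \ref{thm-2} hold.

In particular, if $n=2$, the number of points of $\Gamma$ is at most the number of reentrant vertices of $\Omega^*$. Near each $x_0\in\Gamma$, the set $\overline\Sigma$ is a single arc which ends at $x_0$ and is $C^1$ up to $x_0$. Along this arc,
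$$|T^+(x)-T^-(x)|=\big(2\pi+o(1)\big)\sqrt{\frac{f(x_0)}{g(T(x_0))}}\;\frac{|x-x_0|}{\big|\ln|x-x_0|\big|}.$$
\end{cor}

\begin{proof}
Set $y_0=T(x_0)$. If $\Omega$ is convex, \eqref{eq-v} holds in $\R^n$. If $n=2$, the inequality $\det D^2u\ge c$ implies that $u$ is strictly convex in $\Omega$; see \cite{F2}. Then $\partial v(y_0)=\{x_0\}$, and \eqref{eq-v} holds near $y_0$.

Suppose $\Omega^*$ is convex near $y_0$. For $x$ near $x_0$, the set $\partial u(x)$ is near $y_0$, and it is the convex hull of points of $\overline{\Omega^*}$. So it lies in $\overline{\Omega^*}$, and by Lemma \ref{lem-segment} it is a point. Thus $x_0\notin\overline\Sigma$, a contradiction. Hence $y_0$ lies on a reentrant edge or on a face of dimension at most $n-3$. In the plane, $y_0$ is a reentrant vertex, and it determines $x_0=Dv(y_0)$.
\end{proof}

The last example shows that \eqref{setup} occurs for every cone $W$ with $k\ge2$.

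\begin{example}
Take $a\in\Int W$, and $b\in L^\perp$ with $b\cdot y>0$ on $W\setminus L$. Set $P_i=I+i\,a\otimes b$ and $W_i=P_iW$. These cones converge to $L+[0,\infty)a$, so $\gamma(W_i)\to0$. Let $f=g=1$, $\Omega=B_3$ and $\Omega_i^*=B_{R_i}\setminus W_i$, where $R_i$ is chosen so that the volumes agree.

By the stability of optimal transport, the dual potentials $v_i$, normalized by $v_i(0)=0$, converge to $q$ locally uniformly in $B_3$. For large $i$, Theorem \ref{thm-local} applies to $v_i$ minus a supporting plane at $0$. By \eqref{tip}, the point $x_0=Dv_i(0)\in\Omega$ satisfies $\partial u(x_0)=\{0\}$. So \eqref{setup} holds with the cone $W_i$. The change of variables $x\mapsto P_i^Tx$, $y\mapsto P_i^{-1}y$ preserves optimality and turns $W_i$ into $W$.
\end{example}

\end{document}
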